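\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\SAT}{\mathrm{SAT}}
\newcommand{\collapse}{\mathrm{NP}\subseteq\mathrm{coNP/poly}}
\renewcommand{\phi}{\varphi}

\title{Privacy Meets Lossy Kernelization:\\ No Efficient Scheme for Connected Vertex Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

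\begin{document}
\maketitle

\begin{abstract}
We study the size of approximate kernels. Lokshtanov, Panolan, Ramanujan and Saurabh (STOC 2017) gave a $(1+\eps)$-approximate kernel of size $k^{O(1/\eps)}$ for Connected Vertex Cover, and asked whether size $f(\eps)\cdot k^{O(1)}$ is possible.

We show that it is not, unless $\collapse$. The exponent must be $\Omega(1/\eps)$, which is tight up to a constant factor. The same lower bound holds for Steiner Tree parameterized by the number of terminals. For $d$-Hitting Set, every constant approximation ratio requires size $k^{\Omega(d)}$. This answers a second question of Lokshtanov et al., on approximate compression of Hitting Set.

The main ingredient is a $3$-uniform hypergraph on $n$ vertices that consists of $n^{\Omega(1)}$ induced matchings of size $\Omega(n)$. Its construction resembles an idea of Kamath, Kumar and Manurangsi: if an implicit representation is private, then one small pool of representations serves every input.
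\end{abstract}

\section{Introduction}

Kernelization is the theory of polynomial-time preprocessing. It asks how far an instance with parameter $k$ can be shrunk before it is handed to an expensive solver. For many basic problems, including Connected Vertex Cover and Steiner Tree, exact preprocessing cannot reach size $k^{O(1)}$ unless $\collapse$~\cite{DLS14}. Lokshtanov, Panolan, Ramanujan and Saurabh~\cite{LPRS17} therefore introduced \emph{lossy} kernels, which may lose a small factor in the objective. We work with the following relaxation of their notion.

\begin{definition}[Approximate Compression, after \cite{LPRS17}]\label{def:compression}
An \emph{$\alpha$-approximate compression of size $g$} for a parameterized minimization problem has three parts:
\begin{enumerate}[nosep]
\item \textbf{Compressor:} a deterministic polynomial-time algorithm that maps an instance $(I,k)$ to a string $y$ of at most $g(k)$ bits.
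\item \textbf{Solver:} an arbitrary function $\cS$ on strings, with polynomially bounded output length.
\item \textbf{Lifter:} a deterministic polynomial-time algorithm that, given $(I,k)$ and $\cS(y)$, outputs a feasible solution of $(I,k)$ whose value is at most $\alpha$ times the optimum.
\end{enumerate}
\end{definition}

Every $\alpha$-approximate kernel or compression in the sense of~\cite{LPRS17} fits this definition: $y$ is the reduced instance and $\cS(y)$ is an optimal solution to it.

The first example in~\cite{LPRS17} is Connected Vertex Cover. For every $\eps>0$ it has a $(1+\eps)$-approximate kernel of size $k^{O(1/\eps)}$. Such a family is called a polynomial-size approximate kernelization scheme (PSAKS). The same paper gives a PSAKS for Steiner Tree, with an exponent that is exponential in $1/\eps$. A scheme is \emph{efficient} (an EPSAKS) if its size is $f(\eps)\cdot k^{c}$ for a constant $c$ independent of $\eps$. Whether Connected Vertex Cover has an EPSAKS was left open in~\cite{LPRS17}. See~\cite{FKLM20} for a survey of the area.

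For exact kernels, lower bounds on the exponent are well understood. For example, $d$-Hitting Set has no kernel of size $O(k^{d-\delta})$ for any $\delta>0$ unless $\collapse$~\cite{DvM14}, and similar bounds hold for covering and packing with sets of size $d$~\cite{DM12,HW12}. Those reductions do not create a constant gap, so they do not apply to lossy kernels. In fact, Fomin et al.~\cite{FLLSTZ23} beat the exact bound for $d$-Hitting Set with an approximation ratio below $d$, using a constant number of solver calls of nearly linear size. On the other side, \cite{LPRS17} rules out polynomial-size lossy kernels for Longest Path and for Set Cover with sets of unbounded size. These results do not address how the exponent grows for problems that do have a PSAKS.

\subsection{Our Contributions}

We prove the following, assuming $\mathrm{NP}\not\subseteq\mathrm{coNP/poly}$.
\begin{itemize}[nosep]
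\item \textbf{Connected Vertex Cover and Steiner Tree:} A $(1+\eps)$-approximate compression requires size $k^{\Omega(1/\eps)}$ (Theorem~\ref{thm:cvc}). Hence neither problem has an EPSAKS, and the optimal exponent for Connected Vertex Cover is $\Theta(1/\eps)$.
\item \textbf{Hitting Set:} For every constant $\alpha$, an $\alpha$-approximate compression for $d$-Hitting Set requires size $k^{\Omega_\alpha(d)}$. Also, Hitting Set parameterized by the universe size has no constant-factor approximate compression of polynomial size (Theorem~\ref{thm:hs}). In~\cite{LPRS17} the latter was proved for kernels only, under other assumptions, and the case of compressions was posed as an open problem.
\end{itemize}
To the best of our knowledge, both questions had remained open.

\subsubsection{Lower Bounds from Induced Matchings}

A lower bound on the exponent is proved by packing $t$ instances of SAT into one instance whose parameter is a small power of $t$. A solution to the packed instance first selects one of the $t$ instances and then solves it. For a lossy lower bound, cheating in the selection must cost a \emph{constant fraction} of the optimum, although every gadget has constant size.

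This calls for many matchings on a common vertex set, each of linear size and each \emph{induced}: its vertices contain no edge of another matching. Selecting the vertices of one matching then enables linearly many disjoint gadgets for one instance, and none for the others. Graphs of this kind are called Ruzsa--Szemer\'edi graphs~\cite{RS78}. Their relevance to lossy kernels was noticed, on the algorithmic side, in~\cite{FLLSTZ23}. The construction of Fischer et al.~\cite{FLNRRS02} gives $n^{\Omega(1/\log\log n)}$ induced matchings of linear size, which is too few for our purpose. We show that edges of size three allow $n^{\Omega(1)}$ of them (Theorem~\ref{thm:rs}). We know of no earlier polynomial bound for any constant edge size.

\subsubsection{Induced Matchings from Privacy}

Kamath, Kumar and Manurangsi~\cite{KKM26} study the implicit representations of Gupta et al.~\cite{GLMRT10}. There a differentially private encoder publishes a representation, which a decoder interprets with the help of the input. Their key idea is that privacy forces a small, input-independent pool of representations to work for all inputs. A decoder with one-sided error can then take this pool as non-uniform advice.

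They use this idea to show that certain encoders do not exist. Our construction has a similar shape, but builds a private encoder in order to get a pool. Our encoder splits its input $b$ into three representations, each of which is perfectly private on its own. Decoders holding $b$ accept all three with constant probability, and decoders holding another input never do. The pool is the vertex set of our hypergraph. Privacy makes the accepted triples of each input spread over a constant fraction of the pool, so the matchings are large. One-sided error makes them induced. The hypergraph then serves as advice for our reductions.

The difficulty is to keep the pool polynomial. Each representation may spend only $O(1)$ bits per input bit, whereas ordinary additive secret sharing over a large enough modulus spends a growing number. We use heavy-tailed integer shares instead. They have infinite mean but constant entropy, and, as Simons~\cite{Sim77} discovered, the marginals of three such variables need not determine the mean of their sum.

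\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$. A \emph{matching} is a family of pairwise disjoint sets, called edges, and $V(M)$ is the union of the edges of $M$. A 3-CNF formula has at most three literals per clause, and clauses may repeat. A partial assignment \emph{falsifies} a clause if it makes all its literals false. A distribution on $\Z_{\geq0}$ is \emph{geometric} if it gives mass $2^{-g-1}$ to each $g$.

\subsection{Problem Definitions}

\paragraph{Connected Vertex Cover:} Given a graph, find a smallest vertex set that meets every edge and induces a connected subgraph.

\paragraph{Steiner Tree:} Given a graph and $k$ terminals, find a tree with the fewest edges that contains all terminals. The parameter is $k$.

\paragraph{Hitting Set:} Given a family of subsets of a universe, find a smallest set of elements that meets all of them. In \textbf{$d$-Hitting Set}, all subsets have size at most $d$.

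\medskip
Connected Vertex Cover and $d$-Hitting Set are parameterized by the solution size. As in~\cite{LPRS17}, this means that $k$ is given with the input and a feasible solution $S$ has value $\min\{|S|,k+1\}$. We always write $\opt(I)$ for the ordinary, uncapped optimum.

\subsection{Gap Compositions}

The next notion combines the gap compositions of~\cite{LPRS17} with the weak compositions of~\cite{DM12,HW12}.

\begin{definition}[Gap Composition]\label{def:composition}
Let $t=t(s)\geq1$ be polynomially bounded. An \emph{$\alpha$-gap composition} is a polynomial-time algorithm, with advice of polynomial length depending only on $s$, that maps $x_1,\dots,x_t\in\{0,1\}^s$ to an instance $(I,k)$ and a number $K$ such that:
\begin{itemize}[nosep]
\item (Completeness) If some $x_i$ is in $\SAT$, then $\opt(I)\leq K$.
\item (Soundness) If no $x_i$ is in $\SAT$, then $\opt(I)>\alpha K$.
\end{itemize}
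When the parameter is the solution size, we also require $k\geq\alpha K$.
\end{definition}

\subsection{PCPs and Expanders}

We use three published results.

\begin{theorem}[PCP Theorem \cite{ALMSS98}, in the form of \cite{Fei98}]\label{thm:pcp}
There are $\gamma_0>0$ and a polynomial-time map from strings $x$ to formulas with exactly three distinct variables per clause and exactly five occurrences per variable, with the following property. If $x\in\SAT$, the formula is satisfiable. Otherwise every assignment violates at least a $\gamma_0$ fraction of its clauses.
\end{theorem}

\begin{theorem}[PCPs of Proximity \cite{BGHSV06,DR06,Din07}]\label{thm:pcpp}
For every $\delta>0$ there are $\kappa>0$ and a polynomial-time algorithm that maps a circuit $\Phi$ on $n$ inputs to a 3-CNF formula $\psi(x,y)$ such that:
\begin{itemize}[nosep]
\item If $\Phi(x)=1$, then $\psi(x,y)$ holds for some $y$.
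\item If $(x,y)$ violates at most a $\kappa$ fraction of the clauses, then $x$ is within Hamming distance $\delta n$ of an input accepted by $\Phi$.
\end{itemize}
\end{theorem}

\begin{theorem}[Expanders; see \cite{HLW06}]\label{thm:expander}
There is a constant $D_0$ such that, for every $N$, some multigraph on $N$ vertices has maximum degree at most $D_0$ and at least $|S|$ edges leaving each set $S$ of at most $N/2$ vertices.
\end{theorem}

It is convenient to give all formulas the same shape.

\begin{observation}\label{obs:padding}
There are $\gamma\in(0,1)$ and a polynomial $p(s)\geq s$ with the following property. Given $x\in\{0,1\}^s$ and $m\geq p(s)$, one can compute in time $m^{O(1)}$ a 3-CNF formula with $m$ variables and $2m$ clauses, in which every variable occurs in at most seven clauses. It is satisfiable if $x\in\SAT$. Otherwise every assignment violates at least $\gamma m$ clauses.
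\end{observation}

\begin{proof}
Let the formula from Theorem~\ref{thm:pcp} have $N\leq p(s)$ variables, and take $\lfloor m/N\rfloor$ disjoint copies. They have between $m/2$ and $m$ variables, and hence between $5m/6$ and $5m/3$ clauses. Pad with new variables and with clauses $z\vee\neg z$, at most two for each variable $z$. Set $\gamma=5\gamma_0/6$.
\end{proof}

\section{Induced Matchings}\label{sec:rs}

In this section we prove the following unconditional result.

\begin{theorem}\label{thm:rs}
There is a constant $\mu>0$ such that the following holds for every power of four $q\geq4$. On a set of $n=3q^{72}$ vertices there are matchings $M_1,\dots,M_q$, each consisting of $\lceil\mu n\rceil$ triples, such that no edge of $M_{b'}$ is contained in $V(M_b)$ when $b'\neq b$.
\end{theorem}

We derive it from a scheme that resembles the encoder--decoder pairs with one-sided error used in~\cite{KKM26}.

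\begin{definition}[Private Sharing Scheme]\label{def:sharing}
A \emph{private sharing scheme} for $[q]$ with a finite pool $\cC$ consists of a randomized encoder $\cE:[q]\to\cC^3$ and deterministic decoders $\cD_1,\cD_2,\cD_3:[q]\times\cC\to\{\mathrm{YES},\mathrm{NO}\}$. We say that $b$ \emph{accepts} $(C_1,C_2,C_3)$ if $\cD_a(b,C_a)=\mathrm{YES}$ for all $a\in[3]$. We require:
\begin{itemize}[nosep]
\item (Privacy) For every $b$, each of the three coordinates of $\cE(b)$ is uniform on $\cC$.
\item (Acceptance) Every $b$ accepts $\cE(b)$ with probability at least $\pi$, the \emph{success probability}.
\item (Rejection) If $b'\neq b$, then $b$ accepts no triple in the support of $\cE(b')$.
\end{itemize}
\end{definition}

In particular, each single coordinate is $0$-differentially private.

\subsection{From Privacy to Induced Matchings}

\begin{lemma}\label{lem:privacy-to-matchings}
Suppose $[q]$ has a private sharing scheme with pool $\cC$ and success probability $\pi$. Then there are matchings $M_1,\dots,M_q$ on $[3]\times\cC$, each with at least $\pi|\cC|/3$ triples, such that no edge of $M_{b'}$ is contained in $V(M_b)$ when $b'\neq b$.
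\end{lemma}

\begin{proof}
Identify $(C_1,C_2,C_3)$ with the set $\{(1,C_1),(2,C_2),(3,C_3)\}$. Among the triples in the support of $\cE(b)$ that $b$ accepts, choose a maximal matching $M_b$. By maximality and acceptance, $\cE(b)$ meets $V(M_b)$ with probability at least $\pi$. By privacy, it contains any fixed vertex with probability $1/|\cC|$. Hence $\pi\leq3|M_b|/|\cC|$.

Every $(a,C)\in V(M_b)$ has $\cD_a(b,C)=\mathrm{YES}$. So $b$ would accept any edge of $M_{b'}$ inside $V(M_b)$, which the rejection guarantee forbids.
\end{proof}

\subsection{Sharing One Bit}

The coupling below is not new. The phenomenon is due to Simons~\cite{Sim77}; see also Puccetti, Rigo, Wang and Wang~\cite{PRWW19} for couplings of this form with powers of two.

\begin{lemma}\label{lem:bit}
For each $u\in\{0,1\}$ there is a distribution $P_u$ on triples $(g_1,g_2,g_3)\in\Z_{\geq0}^3$ under which each $g_a$ is geometric and
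\[
2^{g_1}+2^{g_2}-2^{g_3+1}=u \quad\text{always holds.}
\]
\end{lemma}

\begin{proof}
Let $G$ be geometric. For $u=0$, output $(G,G,G)$. For $u=1$, output $(G+1,0,G)$ or $(0,G+1,G)$ according to an independent fair coin. The identity is immediate in both cases. Under $P_1$ we have $\Pr[g_1=0]=1/2$ and $\Pr[g_1=g]=\frac12\cdot2^{-g}$ for $g\geq1$. So $g_1$ is geometric, and by symmetry so is $g_2$.
\end{proof}

\subsection{A Scheme with a Polynomial Pool}

We share a codeword bit by bit. The decoders sort an inner product into periodic layers, a device taken from~\cite{FLNRRS02}.

\begin{lemma}\label{lem:scheme}
For every power of four $q\geq4$, the set $[q]$ has a private sharing scheme with $|\cC|=q^{72}$ and success probability $\pi=1/(2\cdot24^3)$.
\end{lemma}

\begin{proof}
Let $\ell=6\log_2q$, which is a multiple of $12$, and let $\cC=\{0,1\}^{12\ell}$. By Hoeffding's inequality, a Hamming ball of radius $\ell/4$ contains at most an $\exp(-\ell/8)\leq1/q$ fraction of $\{0,1\}^\ell$. So we can greedily choose $u_1,\dots,u_q\in\{0,1\}^\ell$ with pairwise distances at least $\ell/4$. The encoder is Algorithm~\ref{alg:encoder}.

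\begin{algorithm}[H]
\caption{Encoder $\cE$}\label{alg:encoder}
\begin{algorithmic}[1]
\REQUIRE $b\in[q]$.
\FOR{$j=1,\dots,\ell$}
\STATE Independently sample $(g_{1,j},g_{2,j},g_{3,j})\sim P_{u_b(j)}$, where $u_b(j)$ is the $j$th bit of $u_b$.
\ENDFOR
\FOR{$a=1,2,3$}
\STATE Write down $0^{g_{a,1}}\,1\,0^{g_{a,2}}\,1\cdots0^{g_{a,\ell}}\,1$, followed by fresh uniform bits.
\STATE Let $C_a$ be the first $12\ell$ bits of this sequence.
\ENDFOR
\RETURN $(C_1,C_2,C_3)$.
\end{algorithmic}
\end{algorithm}

\textbf{Privacy:} Fix $a$. The numbers $g_{a,1},\dots,g_{a,\ell}$ are independent and geometric. In an infinite sequence of uniform bits, the runs of zeros before the first $\ell$ ones have exactly this distribution, and the bits after the $\ell$th one are again uniform and independent. Hence $C_a$ is uniform on $\cC$.

\textbf{Acceptance:} Call $C\in\cC$ \emph{complete} if it has at least $\ell$ ones. For such a string, let $g_1,\dots,g_\ell$ be the lengths of the runs of zeros before its first $\ell$ ones, and define vectors in $\Z^\ell$ by
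\[
y_1(C)=y_2(C)=(2^{g_j})_{j\in[\ell]},\qquad y_3(C)=(-2^{g_j+1})_{j\in[\ell]}.
\]
The output $C_a$ is complete exactly when $\sum_j(g_{a,j}+1)\leq12\ell$, and then its run lengths are the sampled numbers $g_{a,j}$. This sum has mean $2\ell$. By Markov's inequality and a union bound, all three outputs are complete with probability at least $1/2$. In that case Lemma~\ref{lem:bit} gives
\begin{equation}\label{eq:sum}
y_1(C_1)+y_2(C_2)+y_3(C_3)=u_b.
\end{equation}

Let $w_b=2u_b-(1,\dots,1)\in\{-1,1\}^\ell$. Split $\{0,\dots,2\ell-1\}$ into $24$ intervals of $\ell/12$ integers each. For complete $C$, let $\chi_{a,b}(C)$ be the interval that contains $\langle w_b,y_a(C)\rangle\bmod2\ell$. By averaging, for each $b$ there are intervals $J_{1,b},J_{2,b},J_{3,b}$ such that, with probability at least $1/(2\cdot24^3)$, every coordinate $C_a$ of $\cE(b)$ is complete and has $\chi_{a,b}(C_a)=J_{a,b}$. We let $\cD_a(b,C)=\mathrm{YES}$ exactly when $C$ is complete and $\chi_{a,b}(C)=J_{a,b}$.

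\textbf{Rejection:} Suppose that $b$ accepts a triple $(C'_1,C'_2,C'_3)$ in the support of $\cE(b')$, where $b'\neq b$. Fix a triple $(C_1,C_2,C_3)$ in the support of $\cE(b)$ that $b$ accepts. Let $H\in[\ell/4,\ell]$ be the Hamming distance between $u_b$ and $u_{b'}$. Each position where they differ contributes $1$ to $\langle w_b,u_b-u_{b'}\rangle$. Applying~\eqref{eq:sum} to both triples gives
\[
H=\langle w_b,u_b-u_{b'}\rangle=\sum_{a=1}^3\Big(\langle w_b,y_a(C_a)\rangle-\langle w_b,y_a(C'_a)\rangle\Big).
\]
Modulo $2\ell$, each summand is congruent to an integer of absolute value less than $\ell/12$. So $H\equiv\Delta\pmod{2\ell}$ for some $\Delta$ with $|\Delta|<\ell/4$. But $0<H-\Delta<2\ell$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rs}]
Combine Lemmas~\ref{lem:privacy-to-matchings} and~\ref{lem:scheme}, and let $\mu=\pi/9$. Delete edges until every matching has exactly $\lceil\mu n\rceil$ of them.
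\end{proof}

\section{Lower Bounds}\label{sec:lb}

We now prove our two main theorems. The constants hidden in $O(\cdot)$ may depend arbitrarily on $\eps$, $\alpha$ and $d$.

\begin{theorem}\label{thm:cvc}
There are constants $c_0,\eps_0>0$ such that the following holds unless $\collapse$. For every $\eps\in(0,\eps_0]$, neither Connected Vertex Cover nor Steiner Tree has a $(1+\eps)$-approximate compression of size $O(k^{c_0/\eps})$. In particular, neither problem has an EPSAKS.
\end{theorem}

\begin{theorem}\label{thm:hs}
There is a constant $c_1$ such that the following holds unless $\collapse$. For every $\alpha\geq1$ and $d\geq2^{c_1\alpha}$, $d$-Hitting Set has no $\alpha$-approximate compression of size $O(k^{d/2^{c_1\alpha}})$. Moreover, for every $\alpha\geq1$, Hitting Set parameterized by the universe size has no $\alpha$-approximate compression of polynomial size.
\end{theorem}

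\subsection{From Compression to Advice}

The solver is unbounded, so we cannot run it. As with the encoder in~\cite{KKM26}, we replace it by a small covering set of stored answers. Here the covering set comes from the counting argument of Fortnow and Santhanam~\cite{FS11}. The lemma is essentially known~\cite{DvM14,LPRS17}, and we prove the version we need.

\begin{lemma}\label{lem:advice}
Suppose one of our problems has an $\alpha$-gap composition of $t=t(s)$ strings and an $\alpha$-approximate compression. If, for all large $s$, the compressor outputs at most $t$ bits on every composed instance, then $\collapse$.
\end{lemma}

\begin{proof}
Let $N=\{0,1\}^s\setminus\SAT$. For a tuple $\mathbf x$ of $t$ strings, let $y(\mathbf x)$ be the compressed form of the composed instance.

We first find a set $A$ of $O(s)$ strings such that every $x\in N$ occurs in a tuple $\mathbf x\in N^t$ with $y(\mathbf x)\in A$. Let $W\subseteq N$ be the set of strings not yet covered. Since $y$ takes fewer than $2^{t+1}$ values, some value has at least $(|W|/4)^t$ preimages in $W^t$. At least $|W|/4$ distinct strings occur in these preimages. Add this value to $A$ and repeat. After $O(s)$ steps, $W$ is empty.

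The advice consists of the advice of the composition and the pairs $(y,\cS(y))$ for $y\in A$. On input $x$, a nondeterministic algorithm guesses a tuple $\mathbf x$ containing $x$ and checks that $y(\mathbf x)\in A$. It runs the lifter on the stored answer, and accepts if the resulting solution has size greater than $\alpha K$.

If $x\notin\SAT$, the tuple provided by $A$ leads to acceptance, by soundness. If $x\in\SAT$, every guess has $\opt(I)\leq K$, so the lifted solution has value at most $\alpha K$. When values are capped at $k+1>\alpha K$, this value is still the true size. So every guess is rejected. Thus the complement of $\SAT$ is in $\mathrm{NP/poly}$.
\end{proof}

\subsection{A Robust Selector}

Next we build a formula whose nearly satisfying assignments select one of the induced matchings. The proof uses the expander replacement of Papadimitriou and Yannakakis~\cite{PY91}.

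\begin{lemma}\label{lem:selector}
For every $\delta>0$ there are constants $\eta>0$ and $B,c\geq1$ such that the following exist for every power of four $q\geq4$: an integer $m\in[q,q^c]$; a 3-CNF formula $\Psi$ on a set $X$ of at most $Bm$ variables, each occurring in at most $B$ clauses; a set $V\subseteq X$; and matchings $(M_b)_{b\in\F_q}$ on $V$, each with $m$ triples. Writing $S_b=V(M_b)$, they satisfy:
\begin{itemize}[nosep]
\item (Inducedness) If $b'\neq b$, every edge of $M_{b'}$ has at most two vertices in $S_b$.
\item (Completeness) For every $b$, some satisfying assignment of $\Psi$ equals the indicator of $S_b$ on $V$.
\item (Soundness) If an assignment violates at most $\eta m$ clauses of $\Psi$, then for some $b$ it differs from the indicator of $S_b$ on at most $\delta m$ vertices of $V$.
\end{itemize}
\end{lemma}

\begin{proof}
Take the matchings of Theorem~\ref{thm:rs}, index them by $\F_q$, and call them $M^0_b$. Let $V_0$ be their ground set and $n=|V_0|$. A circuit $\Phi$ of size $O(qn)$ accepts exactly the indicators of the sets $V(M^0_b)$. Apply Theorem~\ref{thm:pcpp} to $\Phi$ with proximity parameter $\delta\mu/2$, obtaining $\kappa$ and $\psi$. Let $R=q^{O(1)}$ be the number of clauses of $\psi$. By repeating all clauses equally often, we may assume $R\geq q$.

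Let $V=V_0\times[R]$, and let $M_b$ consist of the triples $e\times\{j\}$ with $e\in M^0_b$ and $j\in[R]$. Inducedness is preserved, and $m=R\lceil\mu n\rceil$ satisfies $\mu Rn\leq m\leq Rn$.

To build $\Psi$, take $n$ copies of each clause of $\psi$, and replace every occurrence of a variable by a new variable. We call the resulting $Rn$ clauses the \emph{main} clauses. The \emph{cloud} of a variable of $\psi$ is the set of variables that replace it. For $v\in V_0$, we also put the $R$ variables $(v,j)\in V$ in the cloud of $v$. Place a graph from Theorem~\ref{thm:expander} on each cloud, and for each of its edges add two clauses stating that the endpoints are equal. There are at most $4Rn\leq4m/\mu$ variables, each in at most $2D_0+1$ clauses. Completeness follows from that of $\psi$.

For soundness, let $\eta=\min\{\kappa,\delta/2\}$, and consider an assignment that violates at most $\eta m$ clauses. Give each variable of $\psi$ the majority value of its cloud. Call a variable of $\Psi$ a \emph{dissenter} if it differs from this value. By expansion, there are at most as many dissenters as violated equality clauses. Each dissenter lies in at most one main clause. So after all dissenters are flipped, at most $\eta m\leq\kappa Rn$ main clauses are violated. That is, the majority values violate at most a $\kappa$ fraction of $\psi$. They therefore differ from the indicator of some $V(M^0_b)$ on at most $\delta\mu n/2$ vertices of $V_0$. The original assignment differs from the indicator of $S_b$ on at most $R\cdot\delta\mu n/2+\eta m\leq\delta m$ vertices of $V$.
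\end{proof}

\paragraph{Common Setup.}
Let $\gamma$ and $p$ be as in Observation~\ref{obs:padding}. Fix
\[
\delta=\frac{\gamma}{100},\qquad
\beta=\min\Big\{\frac{\eta}{B},\frac{\gamma}{200}\Big\},\qquad
\xi=\frac{\beta}{B+1},
\]
where $\eta,B,c$ come from Lemma~\ref{lem:selector} with this $\delta$. All of these are absolute constants.

Let $r\geq1$ be a constant integer, to be chosen later. Given $s$, let $q$ be the least power of four that is at least $\max\{p(s),2r\}$. The objects of Lemma~\ref{lem:selector} for this $q$ are the advice of our compositions. Put $K_0=|X|+m$, so that
\begin{equation}\label{eq:K}
K_0\leq(B+1)q^c\qquad\text{and}\qquad\xi K_0\leq\beta m.
\end{equation}

We compose $t=q^r$ strings $x_i$. They are indexed by the polynomials $i$ of degree less than $r$ over $\F_q$. Fix $2r$ distinct field elements, and write $i(a)$ for the value of $i$ at the $a$th one. Any values prescribed at $r$ of these points are taken by exactly one index. Finally, let $\phi_i$ be the formula that Observation~\ref{obs:padding} produces from $x_i$ and $m$. All the $\phi_i$ use the same variables $z_1,\dots,z_m$.

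\subsection{Connected Vertex Cover and Steiner Tree}

We go through Set Cover. The gap below does not depend on $r$, and this is what makes the final exponent linear in $1/\eps$.

\begin{lemma}\label{lem:setcover}
In polynomial time one can construct a family of sets whose union is a universe $U$ with $|U|\leq2r(B+2)K_0$, such that:
\begin{itemize}[nosep]
\item (Completeness) If some $x_i$ is in $\SAT$, then $K_0$ sets cover $U$.
\item (Soundness) Otherwise every cover has more than $(1+\xi)K_0$ sets.
\end{itemize}
\end{lemma}

\begin{proof}
The universe has $2r$ \emph{parts} and one \emph{instance block}. Each part has a variable element for every variable in $X$, a clause element for every clause of $\Psi$, and a separate vertex element for every $v\in V$. The instance block has $m$ variable elements and $2m$ clause elements. Thus $|U|\leq2r(B+2)|X|+3m\leq2r(B+2)K_0$. There are two kinds of sets.
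\begin{itemize}
\item A \emph{selector set} is specified by literals $\lambda_1,\dots,\lambda_{2r}$ over $X$. In part $a$ it contains the variable element of $\lambda_a$ and the elements of the clauses containing $\lambda_a$. If $\lambda_a=\neg v$ with $v\in V$, it also contains the vertex element $v$ of part $a$.
\item An \emph{instance set} is specified by an index $i$, a literal $\lambda$ over $z_1,\dots,z_m$, and edges $e_a\in M_{i(a)}$ for $a\in[2r]$. In the instance block it contains the variable element of $\lambda$, and the $j$th clause element whenever the $j$th clause of $\phi_i$ contains $\lambda$. In part $a$ it contains the three vertex elements of $e_a$.
\end{itemize}
Since $r$ is constant, there are polynomially many sets.

\textbf{Completeness:} Suppose $\phi_i$ is satisfiable. For each part $a$, take a satisfying assignment of $\Psi$ that equals the indicator of $S_{i(a)}$ on $V$. For each variable in $X$, choose the selector set that uses its true literal in every part. These $|X|$ sets cover all of part $a$ except the vertex elements of $S_{i(a)}$. Now fix a satisfying assignment of $\phi_i$. For each $j\in[m]$, choose the instance set with index $i$, the true literal of $z_j$, and the $j$th edge of each $M_{i(a)}$. These $m$ sets cover everything that remains.

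\textbf{Soundness:} Consider a cover with at most $K_0+\beta m$ sets. By~\eqref{eq:K}, it suffices to show that some $x_i$ is in $\SAT$. The variable elements force at least $|X|$ selector sets and at least $m$ instance sets. So the cover has at most $|X|+\beta m$ selector sets and at most $(1+\beta)m$ instance sets.

\begin{claim}\label{claim:part}
For each $a\in[2r]$ there is $b_a\in\F_q$ such that at most $(\delta+4\beta)m$ instance sets of the cover have an index $i$ with $i(a)\neq b_a$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:part}]
For each variable in $X$, designate one selector set that covers its variable element in part $a$. The designated sets are distinct, and their literals $\lambda_a$ form an assignment to $X$. At most $\beta m$ selector sets are undesignated. They must cover the element of every violated clause, so at most $B\beta m\leq\eta m$ clauses are violated. By Lemma~\ref{lem:selector}, there is $b_a$ such that at most $\delta m$ vertices of $S_{b_a}$ are assigned $0$.

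Hence selector sets cover at most $(\delta+\beta)m$ of the $3m$ vertex elements of $S_{b_a}$ in part $a$. An instance set covers at most three of them. By inducedness, it covers at most two if $i(a)\neq b_a$. If there are $W$ instance sets of the latter kind, then
\[
3(1+\beta)m-W\geq3m-(\delta+\beta)m,
\]
which gives $W\leq(\delta+4\beta)m$.
\end{proof}

Call an instance set of the cover \emph{stray} if its index has $i(a)\neq b_a$ for more than $r/2$ values of $a$. Summing Claim~\ref{claim:part} over the $2r$ parts shows that at most $4(\delta+4\beta)m<m$ sets are stray. The indices of two non-stray sets agree in at least $r$ points, so they are equal. Let $i^*$ be this common index.

For each $z_j$, designate one instance set that covers its variable element. The literals of these sets form an assignment to $z_1,\dots,z_m$. If it violates the $j$th clause of $\phi_{i^*}$, then the $j$th clause element must be covered by an instance set that is stray or undesignated. At most $\beta m$ instance sets are undesignated, and every instance set contains at most seven clause elements. So the number of violated clauses is at most
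\[
7(4\delta+17\beta)m\leq\tfrac78\gamma m<\gamma m.
\]
By Observation~\ref{obs:padding}, $x_{i^*}\in\SAT$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cvc}]
Let $\eps_0=\xi/(2(B+3))$ and $r=\lfloor\eps_0/\eps\rfloor$, so that $r\geq\eps_0/(2\eps)$. Take the instance of Lemma~\ref{lem:setcover}, and let $\tau$ be the size of its smallest cover. Let $G$ be the incidence graph of elements and sets, together with a root adjacent to all set vertices.

For Steiner Tree, the terminals are $U$ and the root. The set vertices of any tree containing the terminals form a cover. Conversely, any cover induces a connected subgraph together with the terminals. So $\opt=|U|+\tau$. We put $K=|U|+K_0$, and the parameter is $k=|U|+1$.

For Connected Vertex Cover, attach a new leaf to the root and to every element of $U$. A connected vertex cover must contain the neighbor of each leaf, since otherwise it would contain the leaf as an isolated vertex. Connectivity then forces its set vertices to cover $U$. Conversely, $U$, the root and any cover form a connected vertex cover. So $\opt=|U|+1+\tau$. We put $K=|U|+1+K_0$ and $k=2K$.

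In both cases $K\leq2r(B+3)K_0$, and hence $\eps K\leq\xi K_0$. By Lemma~\ref{lem:setcover}, both constructions are $(1+\eps)$-gap compositions of $t=q^r$ strings. By~\eqref{eq:K}, we have $k\leq q^{c+1}$ for large $s$. Let $c_0=\eps_0/(2(c+2))$, so that $c_0/\eps\leq r/(c+2)$. A compression of size $O(k^{c_0/\eps})$ then outputs $O(q^{r(c+1)/(c+2)})$ bits. This is at most $t$ for large $s$, and Lemma~\ref{lem:advice} applies.
\end{proof}

\subsection{Hitting Set}

Here we need an arbitrarily large constant gap. We first compose the instances into a single CNF formula, and then amplify. Call a formula \emph{$\theta$-robustly unsatisfiable} if every partial assignment that leaves at most a $\theta$ fraction of the variables unassigned falsifies a clause.

\begin{lemma}\label{lem:cnf}
In polynomial time one can construct a CNF formula with $2rK_0$ variables and at most $3r+3$ literals per clause. It is satisfiable if some $x_i$ is in $\SAT$, and it is $(\xi/2)$-robustly unsatisfiable otherwise.
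\end{lemma}

\begin{proof}
There are $2r$ parts. Each has its own copy of $X$, of $z_1,\dots,z_m$, and of the clauses of $\Psi$. We write $v^{(a)}$ for the copy of $v$ in part $a$, and likewise for clauses. For every index $i$, every $A\subseteq[2r]$ of size $r$, every choice of edges $e_a\in M_{i(a)}$ for $a\in A$, and every clause $C$ of $\phi_i$, we add the clause
\begin{equation}\label{eq:guarded}
C^{(\min A)}\ \vee\ \bigvee_{a\in A}\ \bigvee_{v\in e_a}\neg v^{(a)}.
\end{equation}

\textbf{Completeness:} Suppose $\phi_{i^*}$ is satisfiable. In part $a$, use a satisfying assignment of $\phi_{i^*}$ and a satisfying assignment of $\Psi$ that equals the indicator of $S_{i^*(a)}$ on $V$. Then~\eqref{eq:guarded} holds for $i=i^*$. If $i\neq i^*$, then $i(a)\neq i^*(a)$ for some $a\in A$. By inducedness, a vertex of $e_a$ is assigned $0$, so~\eqref{eq:guarded} holds again.

\textbf{Soundness:} Suppose no $x_i$ is in $\SAT$. Take a partial assignment with at most $\xi rK_0\leq r\beta m$ unassigned variables. We may assume that it falsifies no copy of a clause of $\Psi$. There is a set $A$ of $r$ parts, each having at most $\beta m$ unassigned variables.

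In a part $a\in A$, any completion violates at most $B\beta m\leq\eta m$ clauses of $\Psi$. By Lemma~\ref{lem:selector}, there is $b_a$ such that the partial assignment gives value $1$ to all but at most $(\delta+\beta)m<m$ vertices of $S_{b_a}$. So it gives value $1$ to all three vertices of some $e_a\in M_{b_a}$.

Let $i$ be the index with $i(a)=b_a$ for all $a\in A$. Any completion of part $\min A$ violates at least $\gamma m$ clauses of $\phi_i$. At most $7\beta m<\gamma m$ of these contain an unassigned variable. So some clause $C^{(\min A)}$ is falsified, and with it the clause~\eqref{eq:guarded} for these choices.
\end{proof}

The amplification is a direct product argument, in the spirit of the combinatorial gap theorem of Barto and Kozik~\cite{BK22} and of Guruswami, Ren and Sandeep~\cite{GRS24}. What matters for us is that the order $h$ of the product does not depend on the clause width.

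\begin{lemma}\label{lem:amplify}
Fix $\theta\in(0,1)$ and integers $L,w\geq1$, and let $h=\lceil8L/\theta\rceil$. Given a CNF formula $F$ with $\nu$ variables and at most $w$ literals per clause, one can construct in polynomial time a Hitting Set instance with $(2\nu)^h$ elements and sets of size at most $(wL+1)2^h$, such that:
\begin{itemize}[nosep]
\item (Completeness) If $F$ is satisfiable, then $\opt\leq\nu^h$.
\item (Soundness) If $F$ is $\theta$-robustly unsatisfiable, then $\opt>L\nu^h/2$.
\end{itemize}
\end{lemma}

\begin{proof}
The elements are the pairs $(T,\sigma)$, where $T\in[\nu]^h$ is a tuple of variables and $\sigma\in\{0,1\}^h$. Consider distinct tuples $T_1,\dots,T_g$ with $1\leq g\leq wL+1$, and lists $\Lambda_1,\dots,\Lambda_g\subseteq\{0,1\}^h$ with at most $L$ strings each. Call this configuration \emph{feasible} if there is one partial assignment that falsifies no clause and, for every $j$, assigns to $T_j$ a string in $\Lambda_j$. For every infeasible configuration, include the set
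\[
\{(T_j,\sigma): j\in[g],\ \sigma\notin\Lambda_j\}.
\]
It is nonempty because $2^h>L$. Feasibility can be tested by trying the constantly many assignments to the variables of $T_1,\dots,T_g$.

\textbf{Completeness:} Fix a satisfying assignment, and take the pair $(T,\sigma)$ whenever it assigns $\sigma$ to $T$. If these $\nu^h$ pairs missed one of our sets, the assignment would show that its configuration is feasible.

\textbf{Soundness:} Suppose that $F$ is $\theta$-robustly unsatisfiable and that $H$ is a hitting set with $|H|\leq L\nu^h/2$. Let $\Lambda(T)=\{\sigma:(T,\sigma)\in H\}$, and call $T$ \emph{short} if $|\Lambda(T)|\leq L$. More than half of all tuples are short. Any collection of at most $wL+1$ short tuples, with the lists $\Lambda(T)$, is feasible, since otherwise $H$ would miss the corresponding set.

Say that position $j$ is \emph{determined} in $T$ if any two strings of $\Lambda(T)$ that agree on the first $j-1$ positions also agree on position $j$. The number of distinct prefixes grows at every undetermined position. So a short tuple has at most $L-1$ undetermined positions.

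\begin{claim}\label{claim:prefix}
There are $j\in[h]$, a prefix $P\in[\nu]^{j-1}$, and a set $Y$ of at least $(1-\theta)\nu$ variables with the following property. For each $v\in Y$, some short tuple $T_v$ begins with $(P,v)$ and has position $j$ determined.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:prefix}]
Call $v$ \emph{bad} for $P$ if there is no such tuple. Suppose that every prefix has more than $\theta\nu$ bad variables. Choose $T$ uniformly at random, and let $Z$ count the entries of $T$ that are bad for the prefix before them. Then $Z$ stochastically dominates a binomial variable with parameters $h$ and $\theta$. Since $h\theta\geq8L$, Chebyshev's inequality gives $\Pr[Z\leq L-1]\leq4/(h\theta)\leq1/2$. However, in a short tuple every bad entry is at an undetermined position. So $Z\leq L-1$ for more than half of all tuples, a contradiction.
\end{proof}

Fix any one of the tuples $T_v$ and call it $T^*$. Let $\Pi$ be the set of length-$(j-1)$ prefixes of strings in $\Lambda(T^*)$, so $|\Pi|\leq L$. For each $\tau\in\Pi$ we choose a set $W_\tau\subseteq Y$ of at most $w$ variables.
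\begin{itemize}[nosep]
\item If, for some $v\in Y$, no string of $\Lambda(T_v)$ begins with $\tau$, let $W_\tau=\{v\}$.
\item Otherwise, for each $v\in Y$, the strings of $\Lambda(T_v)$ that begin with $\tau$ have a common $j$th bit $f_\tau(v)$. The partial assignment $f_\tau$ on $Y$ falsifies some clause. Let $W_\tau$ be the variables of that clause.
\end{itemize}
Consider $T^*$ and the tuples $T_v$ for $v\in\bigcup_\tau W_\tau$. There are at most $wL+1$ of them, so some partial assignment $f$ witnesses their feasibility. Since $T^*$ is among them, $f$ assigns to $P$ a string $\tau\in\Pi$. All these tuples begin with $P$, so $W_\tau$ cannot come from the first case. In the second case $f$ agrees with $f_\tau$ on $W_\tau$, and so it falsifies a clause. This contradicts the choice of $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hs}]
Apply Lemma~\ref{lem:amplify} to the formula of Lemma~\ref{lem:cnf}, with $\theta=\xi/2$, $L=\lceil2\alpha\rceil$, $w=3r+3$ and $\nu=2rK_0$. Then $h$ is at most an absolute constant times $\alpha$, and the sets have size at most $7rL2^h$. Put $K=\nu^h$, and let $k=(2\nu)^h\geq\alpha K$ be the universe size. This is an $\alpha$-gap composition of $t=q^r$ strings under both parameterizations.

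By~\eqref{eq:K}, we have $k\leq q^{(c+1)h}$ for large $s$. So, by Lemma~\ref{lem:advice}, an $\alpha$-approximate compression of size $O(k^{r/((c+2)h)})$ implies $\collapse$. Since $r$ is arbitrary, this proves the second statement.

For the first statement, choose $c_1$ such that $2^{c_1\alpha}\geq14(c+2)hL2^h$ for all $\alpha\geq1$, and let $r=\lfloor d/(7L2^h)\rfloor$. Then $r\geq1$, all sets have size at most $d$, and $r/((c+2)h)\geq d/2^{c_1\alpha}$.
\end{proof}

\section{Conclusion and Open Questions}

We used a private encoder to place polynomially many linear-size induced matchings on one vertex set. This determined the exponent of approximate kernels for Connected Vertex Cover up to a constant factor, and gave lower bounds for Steiner Tree and Hitting Set. We do not settle the following questions.
\begin{enumerate}[nosep]
\item \textbf{Steiner Tree.} Our lower bound on the exponent is $\Omega(1/\eps)$, while the scheme of~\cite{LPRS17} has exponent $2^{O(1/\eps)}$. Which is closer to the truth?
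\item \textbf{Cycle Packing and Disjoint Factors.} The EPSAKS question of~\cite{LPRS17} also covers these two problems. Our reductions do not apply to them.
\item \textbf{Vertex Cover.} Theorem~\ref{thm:hs} says nothing about $d=2$. Relatedly, Lemma~\ref{lem:bit} uses three shares, so our construction does not give Ruzsa--Szemer\'edi \emph{graphs}.
\item \textbf{Dependence on the Ratio.} Can the exponent $d/2^{O(\alpha)}$ in Theorem~\ref{thm:hs} be raised to $d/\alpha^{O(1)}$?
\end{enumerate}

\begin{thebibliography}{FLNRRS02}
\small
\bibitem[ALMSS98]{ALMSS98} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM}, 1998.
\bibitem[BGHSV06]{BGHSV06} E.~Ben-Sasson, O.~Goldreich, P.~Harsha, M.~Sudan, and S.~Vadhan. Robust PCPs of proximity, shorter PCPs, and applications to coding. \emph{SIAM J. Comput.}, 2006.
\bibitem[BK22]{BK22} L.~Barto and M.~Kozik. Combinatorial gap theorem and reductions between promise CSPs. In \emph{SODA}, 2022.
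\bibitem[Din07]{Din07} I.~Dinur. The PCP theorem by gap amplification. \emph{J. ACM}, 2007.
\bibitem[DLS14]{DLS14} M.~Dom, D.~Lokshtanov, and S.~Saurabh. Kernelization lower bounds through colors and IDs. \emph{ACM Trans. Algorithms}, 2014.
\bibitem[DM12]{DM12} H.~Dell and D.~Marx. Kernelization of packing problems. In \emph{SODA}, 2012.
\bibitem[DR06]{DR06} I.~Dinur and O.~Reingold. Assignment testers: Towards a combinatorial proof of the PCP theorem. \emph{SIAM J. Comput.}, 2006.
\bibitem[DvM14]{DvM14} H.~Dell and D.~van Melkebeek. Satisfiability allows no nontrivial sparsification unless the polynomial-time hierarchy collapses. \emph{J. ACM}, 2014.
\bibitem[Fei98]{Fei98} U.~Feige. A threshold of $\ln n$ for approximating set cover. \emph{J. ACM}, 1998.
\bibitem[FKLM20]{FKLM20} A.~E. Feldmann, Karthik C.~S., E.~Lee, and P.~Manurangsi. A survey on approximation in parameterized complexity: Hardness and algorithms. \emph{Algorithms}, 2020.
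\bibitem[FLLSTZ23]{FLLSTZ23} F.~V. Fomin, T.-N. Le, D.~Lokshtanov, S.~Saurabh, S.~Thomass\'e, and M.~Zehavi. Lossy kernelization for (implicit) hitting set problems. In \emph{ESA}, 2023.
\bibitem[FLNRRS02]{FLNRRS02} E.~Fischer, E.~Lehman, I.~Newman, S.~Raskhodnikova, R.~Rubinfeld, and A.~Samorodnitsky. Monotonicity testing over general poset domains. In \emph{STOC}, 2002.
\bibitem[FS11]{FS11} L.~Fortnow and R.~Santhanam. Infeasibility of instance compression and succinct PCPs for NP. \emph{J. Comput. Syst. Sci.}, 2011.
\bibitem[GLMRT10]{GLMRT10} A.~Gupta, K.~Ligett, F.~McSherry, A.~Roth, and K.~Talwar. Differentially private combinatorial optimization. In \emph{SODA}, 2010.
\bibitem[GRS24]{GRS24} V.~Guruswami, X.~Ren, and S.~Sandeep. Baby PIH: Parameterized inapproximability of Min CSP. In \emph{CCC}, 2024.
\bibitem[HLW06]{HLW06} S.~Hoory, N.~Linial, and A.~Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.}, 2006.
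\bibitem[HW12]{HW12} D.~Hermelin and X.~Wu. Weak compositions and their applications to polynomial lower bounds for kernelization. In \emph{SODA}, 2012.
\bibitem[KKM26]{KKM26} P.~Kamath, R.~Kumar, and P.~Manurangsi. Differential privacy meets fixed parameter tractability: Algorithms and lower bounds. arXiv:2609.12508, 2026.
\bibitem[LPRS17]{LPRS17} D.~Lokshtanov, F.~Panolan, M.~S. Ramanujan, and S.~Saurabh. Lossy kernelization. In \emph{STOC}, 2017.
\bibitem[PRWW19]{PRWW19} G.~Puccetti, P.~Rigo, B.~Wang, and R.~Wang. Centers of probability measures without the mean. \emph{J. Theoret. Probab.}, 2019.
\bibitem[PY91]{PY91} C.~H. Papadimitriou and M.~Yannakakis. Optimization, approximation, and complexity classes. \emph{J. Comput. Syst. Sci.}, 1991.
\bibitem[RS78]{RS78} I.~Z. Ruzsa and E.~Szemer\'edi. Triple systems with no six points carrying three triangles. In \emph{Combinatorics (Keszthely, 1976)}, 1978.
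\bibitem[Sim77]{Sim77} G.~Simons. An unexpected expectation. \emph{Ann. Probab.}, 1977.
\end{thebibliography}

\end{document}
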